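\documentclass[11pt]{article}
\usepackage[small]{titlesec}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\centerline{\bf \Large Smooth limits of the collapsing K\"ahler-Ricci flow}

\bigskip\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract} \ We prove that when the K\"ahler-Ricci flow collapses a Fano bundle in finite time, its limit is a smooth K\"ahler metric on the base. The initial metric is arbitrary, and no stability or curvature condition is imposed on the fibre. This follows from a regularity theorem which holds at every finite time singularity: the limiting potential is infinitely differentiable along all holomorphic vector fields defined near a fibre of the contraction, and also with respect to the initial metric.

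\section{Introduction}

On a compact K\"ahler manifold $X$, the finite time singularities of Hamilton's Ricci flow \cite{H} are expected to be governed by complex geometry. In the analytic minimal model program of Song and Tian \cite{ST2}, each singularity carries out a contraction $\Phi: X\to Y$. If $\Phi$ is bimeromorphic, the flow should perform a surgery and go on. If $\dim Y<\dim X$, it should collapse the fibres and leave behind a K\"ahler metric on $Y$, from which the program can start again.

Song and Weinkove \cite{SW2} established the first picture for blow-downs of exceptional divisors. Their canonical surgical contractions combine two kinds of convergence: Gromov-Hausdorff convergence of the whole manifold, and smooth convergence to a K\"ahler metric away from the divisors. They also showed that on an algebraic surface the flow makes finitely many such contractions, after which it either exists for all time or collapses.

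Gromov-Hausdorff convergence at an arbitrary finite time singularity has recently been proved by Jian and Song \cite{JS4}. Smoothness of the limit off the exceptional set is well understood when the volume does not collapse \cite{TZ}, because the equation stays locally uniformly parabolic there. When the flow collapses, the equation degenerates at every point. It is then a basic question whether the limit is a smooth K\"ahler metric on the base (for background see \cite{ST2, SSW, To}). For collapsing at infinite time, the higher order theory was completed by Hein, Lee and Tosatti \cite{HLT}.

Most work on finite time collapsing concerns \emph{Fano bundles}, for which $\Phi$ is a holomorphic fibre bundle with Fano fibre $F$. Symmetric solutions on Hirzebruch surfaces were studied in \cite{SW1}. For general initial metrics, bounds in the base directions were obtained by Song, Sz\'ekelyhidi and Weinkove \cite{SSW} and by Fu and Zhang \cite{FZ}. Building on \cite{JST}, Jian and Song \cite{JS1, JS2} showed that tangent flows split, that the curvature is of Type I if $F$ is K\"ahler-Einstein, and that the limiting potential is $C^{1,1}$. Ruled surfaces are also treated in \cite{CCHZ, XZ}. The $C^{1,1}$ estimate makes the limit metric bounded, and it is the best regularity that we have found in the literature.

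We show that the limit is $C^\infty$ for every $F$. To see the difficulty, take $X=Y\times F$ with an initial metric which is not a product. After rescaling, the fibres should follow the normalized K\"ahler-Ricci flow on $F$. For some $F$ that flow has unbounded curvature and converges to a singular variety \cite{LTZ}. There is then no smooth model about which to linearize, and one might expect the singularities of the fibres to limit the regularity on the base. We prove that they do not.

We now make this precise. Let $(X,\omega_0)$ be a compact K\"ahler manifold of dimension $n$, and let $\omega=\omega(t)$ be the solution of
\begin{equation}\label{krf}
\frac{\partial}{\partial t}\omega=-\Ric(\omega),\qquad \omega|_{t=0}=\omega_0,
\end{equation}
on its maximal interval $[0,T)$, with $T<\infty$. Let $\Phi:X\to Y$ be a surjective holomorphic map with connected fibres onto a compact normal K\"ahler space $(Y,\omega_Y)$ such that
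\begin{equation}\label{class}
[\omega_0]+2\pi T\,c_1(K_X)=[\Phi^*\omega_Y].
\end{equation}
Such a map always exists. This is Kawamata's base-point-free theorem when $[\omega_0]$ is a multiple of a rational class, and a theorem of Hacon and Xie in general (see \cite[Theorem 2.1]{JS3}).

Put $\theta=\Phi^*\omega_Y$, and choose a volume form $\Omega$ with $\Ric(\Omega)=(\omega_0-\theta)/T$. Then
\begin{equation}\label{ma}
\omega=\theta+(T-t)\Ric(\Omega)+\ddbar\varphi,\qquad \dot\varphi=\log\frac{\omega^n}{\Omega},
\end{equation}
with $\varphi|_{t=0}=0$. As $t\to T^-$, the potential $\varphi$ converges uniformly to the pull-back of a continuous function $\varphi_T$ on $Y$ (see Section \ref{secpoly}). The limit of the flow is the current $\omega_T=\omega_Y+\ddbar\varphi_T$.

Our main result is the following.

\begin{theorem}\label{thmbundle}
Let $Y^\circ$ be an open subset of the regular part of $Y$ over which $\Phi$ is a holomorphic fibre bundle, with fibre $F$. Then:
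\begin{enumerate}
\item[(i)] $\omega_T$ is a smooth K\"ahler metric on $Y^\circ$.
\item[(ii)] Let $B\subset Y^\circ$ be a coordinate ball with a trivialization $\Phi^{-1}(B)=B\times F$, and let $B'\Subset B$ be a concentric ball. For every $k\ge 0$ and $\ve>0$ there is a constant $C$ such that
$$\big\|\,\omega(t)|_{B\times\{z\}}-\omega_T\big\|_{C^k(B')}\le C(T-t)^{1-\ve},\qquad \text{for all } z\in F,\ t\in[0,T).$$
\item[(iii)] For $y_0\in B'$, let $\omega^{y_0}(t)$ be the product of the constant metric $\omega_T(y_0)$ on $B$ and the metric $\omega(t)|_{\{y_0\}\times F}$ on $F$. For every $\ve>0$ there is a constant $C$ such that, at all points $(y,z)\in B'\times F$,
$$e^{-\mu}\omega^{y_0}(t)\le\omega(t)\le e^{\mu}\omega^{y_0}(t),\qquad \mu=C(T-t)^{-\ve}\big(|y-y_0|+\sqrt{T-t}\,\big).$$
\item[(iv)] If $Y^\circ=Y$, then the distance functions $d_t$ of $\omega(t)$ and $d_T$ of $\omega_T$ satisfy
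$$|d_t(x,x')-d_T(\Phi(x),\Phi(x'))|\le C\sqrt{T-t},\qquad\text{for all } x,x'\in X.$$
In particular, $(X,\omega(t))$ converges in the Gromov-Hausdorff sense to the smooth K\"ahler manifold $(Y,\omega_T)$.
\end{enumerate}
\end{theorem}

Thus on a Fano bundle the flow can be restarted on the base from smooth initial data. Part (iii) says that the flow is asymptotically a product over balls of radius $(T-t)^\gamma$, for any $\gamma>0$. Such balls can be much larger than the parabolic scale, and the estimate holds at every point, however large the curvature is there.

By the theorem of Fischer and Grauert \cite{FG}, one can take $Y^\circ$ to be Zariski open and dense whenever the general fibres of $\Phi$ are biholomorphic to each other. This is automatic when $\dim Y=n-1$, and so it covers every collapse of a surface onto a curve in \cite[Theorem 1.2]{SW2}.

\begin{remark}
The exponent in (ii) cannot exceed $1$, as product solutions show. Nor can (ii) be replaced by smooth convergence of $\omega(t)$ on the total space. Indeed, take a product solution whose fibre is a K\"ahler-Ricci soliton which is not Einstein. With respect to a fixed metric, $\omega(t)|_F$ has $L^1$ norm $O(T-t)$. At a minimum point of the soliton potential its norm is at least $c(T-t)^{1-c}$ for some $c>0$. By interpolation, its $C^k$ norms cannot all remain bounded.
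\end{remark}

Theorem \ref{thmbundle} comes from an estimate which holds at every finite time singularity, collapsing or not. To state it, we let the initial metric vary. Let $\psi_\lambda$ be a smooth family of smooth functions on $X$ with $\omega_0+\ddbar\psi_\lambda>0$, where $\lambda$ lies in an open subset of $\mathbb{R}^d$. We solve (\ref{ma}) with $\varphi|_{t=0}=\psi_\lambda$. All of these flows have the same singular time $T$ and the same map $\Phi$. We write $L_D$ for the Lie derivative along a vector field $D$, and set $L_D=\partial/\partial\lambda^j$ if $D=\partial/\partial\lambda^j$.

\begin{theorem}\label{thmgeneral}
Let $U\subset Y$ be open and let $k\ge1$. Suppose that each of $D_1,\ldots,D_k$ is either the real part of a holomorphic vector field on $\Phi^{-1}(U)$ or one of the derivatives $\partial/\partial\lambda^j$. Then for every $\ve>0$ and every compact set $K\subset U$,
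\begin{equation}\label{mainest}
|L_{D_k}\cdots L_{D_1}\omega|_{\omega}+|D_k\cdots D_1\dot\varphi|\le C(T-t)^{-\ve}\qquad\text{on } \Phi^{-1}(K)\times[0,T),
\end{equation}
where $C$ is locally uniform in $\lambda$. In particular, $D_k\cdots D_1\varphi$ converges uniformly on $\Phi^{-1}(K)$ as $t\to T^-$, at the rate $(T-t)^{1-\ve}$.
\end{theorem}

Taking only derivatives in $\lambda$, we find that the limit at the singular time depends smoothly on the initial metric.

\begin{corollary}\label{corparam}
The map $\lambda\mapsto\varphi_T$ is $C^\infty$ as a map into the Banach space $C^0(Y)$.
\end{corollary}

The theorem also gives regularity along the strata of a general contraction.

\begin{definition}\label{deftriv}
Let $S\subset Y$ be a locally closed complex submanifold. We say that $\Phi$ is {\bf locally trivial along $S$} if each point of $S$ has a neighborhood $U$ over which $\Phi$ is isomorphic to $\mathrm{id}\times\Phi':B\times X'\to B\times Y'$, where $B$ is a ball and $S\cap U=B\times\{y'\}$ for some $y'\in Y'$.
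\end{definition}

\begin{corollary}\label{corstrata}
If $\Phi$ is locally trivial along $S$, then $\omega_Y|_S+\ddbar(\varphi_T|_S)$ is a smooth K\"ahler metric on $S$.
\end{corollary}

For example, if $\Phi$ is the blow-down with center a submanifold $S$ of a manifold $Y$, then the flow induces a smooth K\"ahler metric on $S$, although the whole divisor over $S$ is singular for the flow.

We do not prove smoothness in directions along which the complex structure of the fibre varies. For general Fano fibrations, the smoothness question is therefore not settled by this paper.

The proof rests on a linear estimate, Proposition \ref{prophessian}: the complex Hessian of a solution $w$ of the heat equation along the flow grows more slowly than any power of $(T-t)^{-1}$. The maximum principle does not seem to give this, since the evolution of $\ddbar w$ involves the full curvature tensor. Instead we study the one-form $d^cw$ modulo exact forms, with respect to the conjugate heat kernel.

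This quantity, with closed forms in place of exact ones, was introduced by Jian and Song \cite{JS3} for the Ricci potential, in their proof of the Type I bound for the scalar curvature. On a shrinking soliton its decay is governed by a classical Bochner identity for divergence-free vector fields (compare \cite{CM}). The elliptic counterpart is the Liouville theorem for harmonic functions of subquadratic growth in \cite{CH, HS}. The new point is Lemma \ref{lemmagap}, which shows by a truncation that the sharp spectral gap survives an error in the soliton equation which is small only in an integral sense. As a result we never pass to a singular limit.

We now give an outline of the paper. In Section \ref{seckey} we prove the key estimates for one-forms. In Section \ref{secpoly} we show that all derivatives of the flow grow at most polynomially. Section \ref{sechess} contains the linear estimate. We prove Theorem \ref{thmgeneral} and its corollaries in Section \ref{sechigher}, and Theorem \ref{thmbundle} in Section \ref{secbundle}.

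A remark about notation: we write $\tau=T-t$, and $C$, $A$ denote constants which may change from line to line. They are independent of time and of base points, and uniform for $\lambda$ in compact sets. We use the Riemannian metric $g=2\omega(\cdot,J\cdot)$. With this choice $\partial_tg=-2\Ric$, $\Delta=\tr_\omega\ddbar$ and $R=\tr_\omega\Ric(\omega)$. We put $\Box=\partial_t-\Delta$.

\section{Key estimates}\label{seckey}

We begin with some standard bounds (see \cite{TZ, ST1} and \cite[Proposition 2.1]{JS3}). Define $u=\tau\dot\varphi+\varphi$. Differentiating (\ref{ma}) gives
\begin{equation}\label{equ}
\ddot\varphi=-R,\qquad \ddbar u=\omega-\theta-\tau\Ric(\omega),\qquad \Box u=\tr_\omega\theta-n.
\end{equation}

\begin{lemma}\label{lemmabasic}
On $X\times[0,T)$ we have $R\ge-C$, $\dot\varphi\le C$, $|\varphi|\le C$ and $\theta\le C\omega$.
\end{lemma}

\begin{proof}
Since $\Box R=2|\Ric|^2$, we have $R\ge-C$. By (\ref{equ}), the functions $\dot\varphi$, $\varphi$ and $u$ are then bounded from above. Since $\Box u\ge-n$, the function $u$ is bounded from below, and hence so is $\varphi=u-\tau\dot\varphi$. The parabolic Schwarz lemma, applied in local embeddings of $Y$, gives $\Box\log\tr_\omega\theta\le C_0\tr_\omega\theta$ wherever $\tr_\omega\theta>0$. The last estimate follows from the maximum principle applied to $\log\tr_\omega\theta-(C_0+1)u$.
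\end{proof}

Fix a base point $(x_0,t_0)\in X\times[T/2,T)$. For $s\in(0,t_0]$, let
$$d\nu_s=(4\pi s)^{-n}e^{-f}dV_{g(t_0-s)}$$
be the conjugate heat kernel measure based at $(x_0,t_0)$. It is a smooth positive probability measure. In an integral with respect to $\nu_s$, all quantities are evaluated at time $t_0-s$. For any smooth function $v$ on spacetime,
\begin{equation}\label{duality}
\frac{d}{ds}\int v\,d\nu_s=-\int\Box v\,d\nu_s,\qquad \lim_{s\to0}\int v\,d\nu_s=v(x_0,t_0).
\end{equation}

Write $\mathcal S=\Ric+\nabla^2f-g/(2s)$. We use three known facts. First, Perelman's entropy \cite{P} along $\nu_s$ tends to $0$ as $s\to0$ and has derivative $-2s\int|\mathcal S|^2d\nu_s$. At $s=t_0$ it is at least $\mu(g(0),t_0)\ge-C$. Hence
\begin{equation}\label{perelman}
\int_0^{t_0}s\int|\mathcal S|^2d\nu_s\,ds\le C.
\end{equation}
Second, $\int(|\nabla f|^2+R)\,d\nu_s\le n/s$ (see \cite[Section 5]{B}). Since $R\ge-C$, this gives
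\begin{equation}\label{fisher}
\int R\,d\nu_s\le\frac ns,\qquad \int|\nabla f|^2d\nu_s\le\frac Cs.
\end{equation}
Third, the logarithmic Sobolev inequality of Hein and Naber \cite{HN} states that, for Lipschitz functions $v$,
\begin{equation}\label{lsi}
\int v^2\log v^2\,d\nu_s\le4s\int|\nabla v|^2d\nu_s\qquad\text{if}\quad\int v^2d\nu_s=1.
\end{equation}

For $\delta>0$, we call $s$ \emph{$\delta$-good} if $s^2\int|\mathcal S|^2d\nu_s\le\delta^2$. By (\ref{perelman}), the set $\mathcal B_\delta$ of the remaining $s\in(0,t_0]$ satisfies
\begin{equation}\label{bad}
\int_{\mathcal B_\delta}\frac{ds}{s}\le C\delta^{-2}.
\end{equation}

For a real one-form $a$, put $\dv_fa=\dv a-\langle\nabla f,a\rangle$, and define
\begin{equation}\label{NEP}
N=\int|a|^2d\nu_s,\qquad E=\int|\nabla a|^2d\nu_s,\qquad P=\int|da|^2d\nu_s.
\end{equation}
Here $|da|^2=\frac12\sum_{i,j}(\nabla_ia_j-\nabla_ja_i)^2$ in an orthonormal frame, so that $|da|^2\le2|\nabla a|^2$. The next lemma is the main estimate of this section.

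\begin{lemma}\label{lemmagap}
For every $\ve\in(0,1)$ there exists $\delta=\delta(\ve)>0$ with the following property. If $s$ is $\delta$-good and $a$ is a smooth one-form with $\dv_fa=0$, then
$$\textrm{\emph{(i)}}\quad E\ge(1-\ve)\frac{N}{2s},\qquad\qquad\textrm{\emph{(ii)}}\quad E\ge\frac{3N}{s}-24P.$$
\end{lemma}

\begin{proof}
After rescaling we may assume that $s=1$ and $N=1$. We may also assume that $E\le3$, since otherwise both inequalities are clear. Write $\nu=\nu_s$, and let $\kappa\in(0,1/10]$ be a constant to be determined.

Applying (\ref{lsi}) to $v=|a|$ gives $\int|a|^2\log|a|^2d\nu\le12$. Since $x\log x\ge-1$, there exists $M=M(\kappa)$ with
$$\int_{\{|a|>M\}}|a|^2d\nu\le\frac{13}{\log M^2}\le\kappa.$$
Put $M'=Me^{2/\kappa}$. Choose a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,M]$, $\chi=0$ on $[M',\infty)$ and $|x\chi'(x)|\le\kappa$. The one-form $b=\chi(|a|)a$ is smooth, and it satisfies $|b|\le M'$ and $\int|b|^2d\nu\ge1-\kappa$. Since $\dv_fa=0$, we have $\dv_fb=\chi'(|a|)\langle\nabla|a|,a\rangle$. Therefore
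\begin{equation}\label{trunc}
|\dv_fb|\le\kappa|\nabla a|,\qquad|\nabla b|\le(1+\kappa)|\nabla a|,\qquad|db|\le|da|+\kappa|\nabla a|.
\end{equation}

The weighted Bochner formula reads
\begin{equation}\label{bochner}
\int\big(|db|^2+(\dv_fb)^2-|\nabla b|^2\big)d\nu=\int(\Ric+\nabla^2f)(b,b)\,d\nu.
\end{equation}
If $\delta M'^2\le\kappa/2$, then the right hand side is at least
$$\frac12\int|b|^2d\nu-M'^2\int|\mathcal S|\,d\nu\ge\frac12-\kappa.$$
Using $|db|^2\le2|\nabla b|^2$ and (\ref{trunc}), we obtain
$$\tfrac12-\kappa\le\big((1+\kappa)^2+\kappa^2\big)E.$$
This gives (i) when $\kappa$ is small enough.

For (ii), we discard the term $-|\nabla b|^2$ in (\ref{bochner}). By (\ref{trunc}),
$$\tfrac12-\kappa\le2P+3\kappa^2E\le2P+9\kappa^2.$$
Hence $P\ge1/8$, and so $3N-24P\le0\le E$.
\end{proof}

Now let $w$ be a smooth real function on $X\times[0,t_0]$, and write $d^cw=J\,dw$. For each $s$, we solve the elliptic equation $\dv_f(d\beta)=\dv_f(d^cw)$ at time $t_0-s$, normalized by $\int\beta\,d\nu_s=0$. The solution is smooth in space and time for $s>0$. Put
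$$a=d^cw-d\beta.$$
Then $\dv_fa=0$, and $a$ has the least $L^2(\nu_s)$ norm among the forms which differ from $d^cw$ by an exact form. Let $N(s)$, $E(s)$ and $P(s)$ be given by (\ref{NEP}). Since $da=dd^cw$, we have
\begin{equation}\label{Pw}
P(s)=c\int|\ddbar w|_\omega^2\,d\nu_s,\qquad N(t_0)\le\sup_X|\nabla w(\cdot,0)|^2,
\end{equation}
for a universal constant $c>0$.

\begin{lemma}\label{lemmaenergy}
If $|\Box w|\le1$, then for every $\ve\in(0,1]$,
\begin{equation}\label{energy}
N'(s)\ge(2-\ve)E(s)-\ve\frac{N(s)}{s}-C_\ve.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta_d$ be the nonnegative Hodge Laplacian, and put $q=\Box w$. The operator $\Delta_d$ commutes with $d$. Since the metric is K\"ahler, it also commutes with $J$ on one-forms. Hence
$$(\partial_t+\Delta_d)a=d^cq-d\Box\beta.$$
In the evolution of $|a|^2$, the Ricci term of the Weitzenb\"ock formula cancels with the variation of the metric. Thus
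$$\Box|a|^2=-2|\nabla a|^2+2\langle a,d^cq-d\Box\beta\rangle.$$
The exact term integrates to zero against $\nu_s$, because $\dv_fa=0$. By (\ref{duality}) and an integration by parts,
$$N'=2E-2\int q\,\dv_f(Ja)\,d\nu_s.$$
We have $|\dv_f(Ja)|\le\sqrt{2n}\,|\nabla a|+|\nabla f||a|$. By (\ref{fisher}), the last integral is at most $C(\sqrt E+\sqrt{N/s})$ in absolute value. The lemma follows from Young's inequality.
\end{proof}

We will integrate (\ref{energy}) in the following way. Let $p\in(0,2]$, and let $h\ge0$ be a continuous function of $s$. Suppose that $N'\ge pN/s-h$ at all $\delta$-good $s$, and that $N'\ge-N/s-h$ at all $s$. Then $m=s^{-p}N$ satisfies
$$m'\ge-\frac3s\,\mathbf 1_{\mathcal B_\delta}\,m-s^{-p}h.$$
Gr\"onwall's inequality and (\ref{bad}) give, for $0<s_1\le s_2\le t_0$,
\begin{equation}\label{gronwall}
s_1^{-p}N(s_1)\le C_\delta\Big(s_2^{-p}N(s_2)+\int_{s_1}^{s_2}s^{-p}h\,ds\Big).
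\end{equation}

\begin{proposition}\label{propmorrey}
If $|\Box w|\le1$, then for every $\ve\in(0,1)$ and $0<s_1\le s_2\le t_0$,
$$\int_0^{s_1}P(s)\,ds\le C_\ve\Big(\frac{s_1}{s_2}\Big)^{1-\ve}\big(N(s_2)+s_2\big).$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemmagap}.(i) and Lemma \ref{lemmaenergy} with $\ve/3$ in place of $\ve$. They give $N'\ge(1-\ve)N/s-C_\ve$ at good $s$, and $N'\ge-N/s-C_\ve$ at all $s$. By (\ref{gronwall}),
\begin{equation}\label{Ndecay}
N(s)\le C_\ve(s/s_2)^{1-\ve}\big(N(s_2)+s_2\big),\qquad 0<s\le s_2.
\end{equation}
Lemma \ref{lemmaenergy} also gives $P\le2E\le2(N'+N/s+C)$. We integrate this over $(0,s_1)$ and use (\ref{Ndecay}).
\end{proof}

\section{Polynomial bounds as $t\to T^-$}\label{secpoly}

The next proposition is the theorem of Jian and Song \cite[Theorem 1.1]{JS3}. We need the constant to be uniform in $\lambda$, so we give a short proof based on Section \ref{seckey}.

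\begin{proposition}\label{propscalar}
We have $R\le C/\tau$ on $X\times[0,T)$.
\end{proposition}

\begin{proof}
It suffices to estimate $R(x_0,t_0)$ for $t_0\ge T/2$. Put $\ell=T-t_0$, so that $\ell\le t_0$, and let $G(s)=\int|\Ric|^2d\nu_s$. Since $\Box R=2|\Ric|^2$, it follows from (\ref{duality}), (\ref{fisher}) and $R\ge-C$ that
\begin{equation}\label{eqG}
\int_\ell^{t_0}G\,ds\le\frac C\ell,\qquad R(x_0,t_0)\le\frac n\ell+2\int_0^\ell G\,ds.
\end{equation}

By (\ref{equ}) and Lemma \ref{lemmabasic}, $\Box u$ is bounded. We may therefore take $w$ in Section \ref{seckey} to be a fixed multiple of $u$. At time $t_0-s$ we have $\tau=\ell+s$. Hence (\ref{equ}) and (\ref{Pw}) give
\begin{equation}\label{PG}
P\le C\big(1+(\ell+s)^2G\big),\qquad(\ell+s)^2G\le C(1+P).
\end{equation}
Fix $\delta=\delta(1/2)$. By Lemma \ref{lemmagap}.(ii) and Lemma \ref{lemmaenergy} with $\ve=1$, we have $N'\ge2N/s-C(1+P)$ at good $s$. We apply (\ref{gronwall}) with $p=2$ and $h=C(1+P)$. Using (\ref{eqG}) and (\ref{PG}),
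$$\ell^{-2}N(\ell)\le C+C\int_\ell^{t_0}(s^{-2}+G)\,ds\le\frac C\ell.$$
Thus $N(\ell)\le C\ell$. Proposition \ref{propmorrey} with $s_1=s_2=\ell$ now gives $\int_0^\ell P\,ds\le C\ell$. By (\ref{PG}) we obtain $\int_0^\ell G\,ds\le C/\ell$, and the result follows from (\ref{eqG}).
\end{proof}

Since $\ddot\varphi=-R$, it follows that
\begin{equation}\label{dotphi}
|\dot\varphi|\le C(1+|\log\tau|).
\end{equation}
Hence $\varphi$ converges uniformly as $t\to T^-$. The limit is continuous and $\theta$-plurisubharmonic, so it is constant on the compact connected fibres of $\Phi$. It therefore descends to a continuous function $\varphi_T$ on $Y$, as stated in the introduction.

\begin{definition}
Let $U\subset Y$ be open, and let $v$ be a smooth function on $\Phi^{-1}(U)\times[0,T)$, possibly depending on $\lambda$. We say that $v$ is {\bf tempered} if each of its derivatives in space and time, of order $\ge0$ and measured with respect to $\omega_0$, is $O(\tau^{-A})$ for some $A$. We say that a quantity is {\bf subpolynomial} if it is $O(\tau^{-\ve})$ for every $\ve>0$. In both cases the bounds are required to be uniform over compact subsets of $U$ and compact sets of parameters $\lambda$.
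\end{definition}

\begin{lemma}\label{lemmatempered}
We have $C^{-1}\tau^A\omega_0\le\omega\le C\tau^{-A}\omega_0$. The function $\varphi$ and all of its derivatives in $\lambda$ are tempered on $X$.
\end{lemma}

\begin{proof}
For the first assertion we follow \cite[Section 3]{JS4}. We have the standard formulas
$$\Box\log\tr_{\omega_0}\omega\le C_0\tr_\omega\omega_0,\qquad\Box(t\dot\varphi-\varphi)=n-\tr_\omega\omega_0.$$
Consider
$$Q=\log\tr_{\omega_0}\omega+(C_0+1)(t\dot\varphi-\varphi).$$
At a maximum of $Q$ occurring at a positive time, $\tr_\omega\omega_0\le C$. Since $\omega^n\le C\Omega$, we also have $\tr_{\omega_0}\omega\le C$ there. Lemma \ref{lemmabasic} then gives $Q\le C$. By (\ref{dotphi}), $\tr_{\omega_0}\omega\le C\tau^{-A}$ and $\omega^n\ge C^{-1}\tau^A\Omega$. This proves the first assertion.

Next we use the interior estimates of Sherman and Weinkove \cite{ShW}. They show that if a solution of the K\"ahler-Ricci flow satisfies $\Lambda^{-1}\omega_0\le\omega\le\Lambda\omega_0$ on a parabolic cylinder of fixed size, then on a smaller cylinder its derivatives of order $m$ with respect to $\omega_0$ are bounded by $C_m\Lambda^{\alpha_m}$. Hence all spatial derivatives of $\omega$ grow at most polynomially in $\tau^{-1}$. By (\ref{ma}) the same is true of the spatial derivatives of $\dot\varphi$, and so of $\varphi$. Time derivatives are controlled by the equation. Thus $\varphi$ is tempered, and so are the coefficients of $\omega$ and of its inverse.

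Finally, let $v$ be a derivative of $\varphi$ in $\lambda$. Differentiating (\ref{ma}) shows that $\Box v$ is a polynomial in $\omega^{-1}$ and the complex Hessians of $\lambda$-derivatives of lower order. By induction $\Box v$ is tempered, and the maximum principle gives $|v|\le C\tau^{-A}$. Around any point $(x,t)$ with $t\ge T/2$, make a linear change of coordinates so that $\omega(x,t)$ is Euclidean. Then rescale a backward parabolic cylinder of radius $c\tau^{A'}$ to unit size. For each $m$, if $A'$ is large and $c$ is small, the rescaled operator is uniformly parabolic with coefficients bounded in $C^m$. The interior Schauder estimates show that $v$ is tempered.
\end{proof}

\section{The complex Hessian of solutions of the heat equation}\label{sechess}

We first treat functions defined on all of $X$. The idea is that Proposition \ref{propmorrey} can be followed down to a scale which is a power of $\tau$. At that scale a tempered function is nearly constant, and the loss incurred on the way is an arbitrarily small power of $\tau$.

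\begin{lemma}\label{lemmaglobal}
If $w$ is a tempered real function on $X$ and $\Box w$ is subpolynomial, then $|\ddbar w|_\omega$ is subpolynomial.
\end{lemma}

\begin{proof}
Put $Q=|\ddbar w|^2_\omega$. By Lemma \ref{lemmatempered}, $Q$ is tempered and $|\Box Q|\le C\tau^{-A}$ for some fixed $A$. Let $t_0\ge T/2$, $\ell=T-t_0$ and $\ve\in(0,1)$. On $X\times[0,t_0]$ we have $|\Box w|\le C_\ve\ell^{-\ve}$. We apply Proposition \ref{propmorrey} to $w/(C_\ve\ell^{-\ve})$ with $s_2=t_0$. By (\ref{Pw}),
$$\int_0^{s_1}\int Q\,d\nu_s\,ds\le C_\ve\,\ell^{-2\ve}s_1^{1-\ve},\qquad 0<s_1\le t_0.$$
On the other hand, (\ref{duality}) gives
$$Q(x_0,t_0)\le\int Q\,d\nu_s+Cs\ell^{-A}.$$
Averaging this over $s\in(0,s_1)$, with $s_1=t_0(\ell/T)^A$, we obtain
$$Q(x_0,t_0)\le C_\ve\,\ell^{-(2+A)\ve}+C.$$
Since $A$ does not depend on $\ve$, this proves the lemma.
\end{proof}

To localize, we need two observations. First, let $\eta$ be the pull-back of a smooth compactly supported function on $Y$. Then $\pm\ddbar\eta$ and $\sqrt{-1}\partial\eta\wedge\overline\partial\eta$ are bounded above by $C\theta$. By Lemma \ref{lemmabasic},
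\begin{equation}\label{cutoff}
|\nabla\eta|+|\Delta\eta|\le C.
\end{equation}
Second, if $\Box v=0$ on $X\times[t_1,t]$, then $\Box|\nabla v|^2\le0$ and $\Box\big(2(t-t_1)|\nabla v|^2+v^2\big)\le0$. By the maximum principle and Duhamel's formula, any smooth function $v$ therefore satisfies
\begin{equation}\label{gradient}
\sup_X|\nabla v(t)|\le\min\Big(\sup_X|\nabla v(t_1)|,\ \frac{\sup_X|v(t_1)|}{\sqrt{t-t_1}}\Big)+\int_{t_1}^t\frac{\sup_X|\Box v(t')|}{\sqrt{t-t'}}\,dt'.
\end{equation}

\begin{proposition}\label{prophessian}
Let $w$ be a tempered real function on $\Phi^{-1}(U)$ such that $\Box w$ is subpolynomial. Then $|w|+|\nabla w|$ is bounded over compact subsets of $U$, and $|\ddbar w|_\omega$ is subpolynomial.
\end{proposition}

\begin{proof}
Let $K\subset U$ be compact, and choose open sets $U\Supset U_0\Supset U_1\Supset\cdots$ which all contain $K$. Let $\eta_j$ be the pull-back of a smooth function which is supported in $U_j$ and equal to $1$ on $U_{j+1}$.

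Suppose that $|w|+|\nabla w|\le C\tau^{-A}$ over $U_j$, where $A\in\{\frac14,\frac34,\frac54,\ldots\}$. For $j=0$ this holds for some such $A$, since $w$ is tempered. By (\ref{cutoff}),
\begin{equation}\label{boxcut}
\Box(\eta_jw)=\eta_j\Box w-w\Delta\eta_j-2\langle\nabla\eta_j,\nabla w\rangle=O(\tau^{-A}).
\end{equation}
The maximum principle and (\ref{gradient}) with $t_1=0$ then give, over $U_{j+1}$,
$$|w|+|\nabla w|\le C+C\int_0^t\frac{(T-t')^{-A}}{\sqrt{t-t'}}\,dt'\le\begin{cases}C\tau^{-(A-1/2)}&\text{if }A>1/2,\\ C&\text{if }A=1/4.\end{cases}$$
After finitely many steps, $|w|+|\nabla w|$ is bounded over some $U_j$. The formula in (\ref{boxcut}) now shows that $\Box(\eta_jw)$ is subpolynomial on $X$. We conclude by applying Lemma \ref{lemmaglobal} to $\eta_jw$, which equals $w$ over $U_{j+1}$.
\end{proof}

\section{Higher order estimates}\label{sechigher}

We now prove Theorem \ref{thmgeneral}. The statement is local on $Y$, so we may assume that $\theta=\ddbar\rho$ on $\Phi^{-1}(U)$, where $\rho$ is the pull-back of a smooth function on $U$. If $D$ is one of $D_1,\ldots,D_k$, then $L_D$ commutes with $\partial_t$ and with $\ddbar$. Define
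\begin{equation}\label{wD}
w_D=D(\rho+\varphi)-\tau\,\frac{L_D\Omega}{\Omega}.
\end{equation}
For product charts of a Fano bundle, the heat equation in the next lemma was used in \cite[Section 3]{JS2}.

\begin{lemma}\label{lemmaheat}
We have $L_D\omega=\ddbar w_D$ and $\Box w_D=0$.
\end{lemma}

\begin{proof}
The first identity follows from (\ref{ma}) and the formula $L_D\Ric(\Omega)=-\ddbar(L_D\Omega/\Omega)$. For the second, compute
$$\partial_tw_D=D\dot\varphi+\frac{L_D\Omega}{\Omega}=\frac{L_D(\omega^n)}{\omega^n}=\tr_\omega L_D\omega=\Delta w_D.\qedhere$$
\end{proof}

For a finite sequence $I=(D_1,\ldots,D_k)$, put $|I|=k$ and $w_I=D_k\cdots D_2w_{D_1}$. Then
$$\ddbar w_I=L_{D_k}\cdots L_{D_1}\omega.$$
Let $H_I$ be the endomorphism of $T^{1,0}X$ obtained by raising an index of $\ddbar w_I$ with $\omega$. Thus $|H_I|=|\ddbar w_I|_\omega$ and $\tr H_I=\Delta w_I$. Differentiating the inverse of the metric gives
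$$L_DH_I=H_{(I,D)}-H_DH_I.$$
We apply $D_k\cdots D_2$ to the equation $\partial_tw_{D_1}=\tr H_{D_1}$. By induction,
\begin{equation}\label{boxwI}
\Box w_I=\sum c_{J_1\ldots J_p}\tr(H_{J_1}\cdots H_{J_p}).
\end{equation}
Here the coefficients are integers, and the sum is over $p\ge2$ and nonempty subsequences $J_1,\ldots,J_p$ of $I$ with $|J_1|+\cdots+|J_p|=k$. In particular, only sequences shorter than $I$ occur on the right hand side.

\begin{proof}[Proof of Theorem \ref{thmgeneral}]
Each $w_I$ is tempered on $\Phi^{-1}(U)$, by Lemma \ref{lemmatempered}. We show by induction on $|I|$ that $|H_I|$ is subpolynomial. If $|I|=1$, then $\Box w_I=0$. If $|I|>1$, then $\Box w_I$ is subpolynomial by (\ref{boxwI}) and the inductive hypothesis. In either case Proposition \ref{prophessian} applies, and it shows that $|H_I|$ is subpolynomial. This is the bound for the first term in (\ref{mainest}).

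It follows that $\partial_tw_I=\tr H_I+\Box w_I$ is subpolynomial. By (\ref{wD}), the difference $\partial_tw_I-D_k\cdots D_1\dot\varphi$ is a fixed smooth function. This gives the bound for the second term in (\ref{mainest}). Integrating it in time proves the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corparam}]
For each $t<T$, the map $\lambda\mapsto\varphi(t)\in C^0(X)$ is smooth. By Theorem \ref{thmgeneral} with $U=Y$, all of its derivatives converge as $t\to T^-$, locally uniformly in $\lambda$. The limit map is therefore smooth, and it takes values in the closed subspace $\Phi^*C^0(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corstrata}]
Use the notation of Definition \ref{deftriv}. The real coordinate vector fields of $B$ are real parts of holomorphic vector fields on $B\times X'$. Choose $x'\in X'$ with $\Phi'(x')=y'$. By Theorem \ref{thmgeneral}, the functions $\varphi(\cdot,x',t)$ converge to $\varphi_T|_S$ in $C^\infty_{\mathrm{loc}}(B)$. Hence $\varphi_T|_S$ is smooth. By (\ref{ma}), the forms $\omega(t)|_{B\times\{x'\}}$ converge smoothly to $\omega_Y|_S+\ddbar(\varphi_T|_S)$. This form is at least $C^{-1}\omega_Y|_S$, because $\theta\le C\omega$.
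\end{proof}

\section{The K\"ahler-Ricci flow on Fano bundles}\label{secbundle}

In this section we prove Theorem \ref{thmbundle}. Part (i) is Corollary \ref{corstrata} with $S=Y^\circ$.

Fix a trivialization $\Phi^{-1}(B)=B\times F$. For real coordinate vector fields $D_1,\ldots,D_k$ on $B$, Theorem \ref{thmgeneral} gives
\begin{equation}\label{rate}
|D_k\cdots D_1(\varphi-\Phi^*\varphi_T)|\le C\tau^{1-\ve}
\end{equation}
over compact subsets of $B$. Together with (\ref{ma}), this proves part (ii).

For the remaining parts we need to estimate the mixed components of the metric. We may assume that $\ve<1/2$.

\begin{lemma}\label{lemmamixed}
Let $\zeta$ and $\xi$ be tangent vectors to $B$ and to $F$ respectively, at a point of $B'\times F$. Then
$$|g(\zeta,\xi)|\le C\tau^{1/2-\ve}\,|\zeta|_{\omega_T}|\xi|_\omega.$$
\end{lemma}

\begin{proof}
We may assume that $t\ge T/2$. Take holomorphic product coordinates $(y^\alpha,z^j)$, and let $e^\Theta$ be the density of $\Omega$ in these coordinates. Then $\omega=\ddbar\phi$, where $\phi=\rho+\varphi-\tau\Theta$. For a real coordinate vector field $D$ on $B$ we have $w_D=D\phi$. The mixed components $\partial_{\bar z^j}\partial_{y^\alpha}\phi$ of $\omega$ are therefore linear combinations of derivatives of the functions $w_D$ along the fibres.

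Let $w_{D,T}=D(\rho+\Phi^*\varphi_T)$. By part (i), it is the pull-back of a smooth function on $B$. In particular, its derivatives along the fibres vanish. Let $\eta$ be a cutoff function which is compactly supported in $B$ and equal to $1$ on $B'$, and put
$$v=\eta\,(w_D-w_{D,T}).$$
By (\ref{rate}), $|v|\le C\tau^{1-\ve}$. Moreover $|\Box v|\le C$. Indeed, $\Box w_D=0$, the quantity $|w_D|+|\nabla w_D|$ is bounded on the support of $\eta$ by Proposition \ref{prophessian}, and (\ref{cutoff}) applies to both $\eta$ and $\eta w_{D,T}$. Now (\ref{gradient}) with $t_1=t-\tau$ gives
$$|\nabla v|\le C\tau^{1/2-\ve}+C\tau^{1/2},$$
and the lemma follows.
\end{proof}

Combining the lemma with part (ii), we obtain on $B'\times F$
\begin{equation}\label{blocks}
|\zeta+\xi|^2_\omega=\big(1+O(\tau^{1-\ve})\big)|\zeta|^2_{\omega_T}+|\xi|_\omega^2+O(\tau^{1/2-\ve})\,|\zeta|_{\omega_T}|\xi|_\omega.
\end{equation}
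This proves (iii) at $y=y_0$ when $t$ is close to $T$. For earlier times it holds after increasing $C$. By Theorem \ref{thmgeneral}, each real coordinate vector field $D$ on $B$ satisfies
$$-C\tau^{-\ve}\omega\le L_D\omega\le C\tau^{-\ve}\omega\qquad\text{on } B'\times F.$$
Integrating along the segment from $(y_0,z)$ to $(y,z)$, we see that the Hermitian forms $\omega(y,z,t)$ and $\omega(y_0,z,t)$ on $\mathbb{C}^{\dim Y}\oplus T_zF$ are equivalent up to the factor $\exp(C\tau^{-\ve}|y-y_0|)$. This completes the proof of (iii).

Finally, suppose that $Y^\circ=Y$, and cover $Y$ by finitely many balls $B'$. We minimize (\ref{blocks}) over $\xi$, with $\ve=1/4$. This shows that the lift of $\zeta\in TY$ which is $\omega$-orthogonal to the fibre has length $(1+O(\sqrt\tau))|\zeta|_{\omega_T}$, and that no other lift is shorter. Projecting paths from $X$ to $Y$, we obtain
$$d_t(x,x')\ge d_T(\Phi(x),\Phi(x'))-C\sqrt\tau.$$
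For the reverse inequality, take a minimizing geodesic of $\omega_T$ from $\Phi(x)$ to $\Phi(x')$, and lift it orthogonally to the fibres, starting at $x$. The lift has length at most $d_T(\Phi(x),\Phi(x'))+C\sqrt\tau$, and it ends in the fibre through $x'$. By the theorem of Jian and Song \cite[Theorem 1.1]{JS4}, every fibre of $\Phi$ has $d_t$-diameter at most $C\sqrt{T-t}$. This gives (iv), and completes the proof of Theorem \ref{thmbundle}. \qed

\end{document}
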